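# Local exact controllability to unbounded weak trajectories for 2D and 3D Navier–Stokes equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Navier–Stokes system with no-slip condition and a force in $L^2(0,T;H^{-1})$ is shown to be locally exactly controllable to every weak solution in dimension two, and to every finite-energy solution in the Ladyzhenskaya–Prodi–Serrin class in dimension three. The control acts in an arbitrary open subset. The target need not be bounded anywhere, and the initial error is small only in $L^2$.

First, an observability inequality is proven for the Oseen–Stokes system, by means of interior Carleman estimates on selected short time intervals, with a weight adapted to the dissipation of the target. The nonlinear result follows by iteration. The same argument gives stabilization, at any rate, by a finite-dimensional sampled feedback.

**Contents.** 1. Introduction. 2. Preliminaries. 3. The Oseen–Stokes system: an estimate on short intervals. 4. The Oseen–Stokes system: null controllability. 5. Controllability of the Navier–Stokes system. Appendix.

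## 1. Introduction

Fix $d\in\{2,3\}$, a bounded connected open set $\Omega\subset\mathbb R^d$ with smooth boundary, and a nonempty open set $\omega\subseteq\Omega$. We consider the controlled Navier–Stokes system
$$\partial_tu-\Delta u+\langle u\cdot\nabla\rangle u+\nabla p=f+\zeta,\qquad \operatorname{div}u=0,\qquad u|_{\partial\Omega}=0. \tag{1.1}$$
Here $f$ is a given force, and the control $\zeta$ is square integrable and vanishes outside $\omega$. The viscosity has been made equal to one by rescaling. Let $\hat u$ be a solution with $\zeta=0$. The system is *locally exactly controllable to $\hat u$* if every initial state close to $\hat u(0)$ can be driven to $\hat u(T)$ at time $T$.

For regular targets this property is due to Imanuvilov [7]. Fernández-Cara, Guerrero, Imanuvilov and Puel [3] proved it for initial errors small in $L^{2d-2}$, assuming
$$\hat u\in L^\infty((0,T)\times\Omega),\qquad \partial_t\hat u\in L^2(0,T;L^\sigma(\Omega)), \tag{1.2}$$
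with $\sigma>1$ if $d=2$ and $\sigma>\frac65$ if $d=3$. See [5, 12] for bounded targets without the second condition. Boundedness is also assumed in the unique continuation theorem of Fabre and Lebeau [2], and in the results on finite-dimensional stabilization to nonstationary trajectories, both internal [1] and from the boundary [13].

Very recently, global controllability with no-slip walls was obtained by Huang, Liu and Zhuo [6] and by Liao, Lü, Wang and Zhang [10]. There the target is reached on a time interval on which it is smooth, or at least satisfies (1.2); see [6, Theorem 4] and [10, Remark 1.2]. Unforced Leray–Hopf solutions always have such intervals.

The natural class of forces in Leray's theory is, however, $L^2(0,T;H^{-1})$. For these forces a solution can be unbounded on every open subset of $(0,T)\times\Omega$, even if it is unique and stable. Is it still possible to reach it? To our knowledge this was not known, even for $d=2$. The obstacle is the pressure: in the Carleman estimates for the Stokes system it uses up the whole gain in the large parameter, so that a bounded drift is already a borderline perturbation.

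We give a positive answer. The precise statements are Theorems 5.2 and 5.3.

**Main Theorem.** *Let $f\in L^2(0,T;V')$, and let $\hat u$ be a weak solution of (1.1) with $\zeta=0$. If $d=3$, assume also that $\hat u\in C([0,T];L^3)$ or that*
$$\hat u\in L^\alpha(0,T;L^\beta),\qquad \tfrac2\alpha+\tfrac3\beta\le1,\quad 3<\beta\le\infty .$$

*(a) For every $u_0\in H$ close enough to $\hat u(0)$ in $L^2$, there are a control $\zeta\in L^2((0,T)\times\omega)$ and a weak solution $u$ of (1.1) with $u(0)=u_0$ and $u(T)=\hat u(T)$. Moreover,*
$$\|u-\hat u\|_{L^\infty(0,T;H)}+\|u-\hat u\|_{L^2(0,T;V)}+\|\zeta\|_{L^2}\le C\|u_0-\hat u(0)\|_{L^2}.$$

*(b) If $\hat u$ is defined for all $t>0$ and the assumptions hold uniformly on unit time intervals, then a finite-dimensional sampled linear feedback, supported in $\omega$, stabilizes (1.1) locally to $\hat u$ at any prescribed exponential rate.*

For $d=2$ there is no condition on the target. For $d=3$ the conditions are the classical ones for weak–strong uniqueness. We do not treat three-dimensional Leray–Hopf targets outside these classes, and we do not assert uniqueness of the controlled solution when $d=3$.

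The proof has three ingredients.

1. We use a Carleman estimate with parameter $k$ only on time intervals of length $4/k$. These can be selected so that the dissipation $\int\|\nabla\hat u\|^2dt$ on them is $O(1/k)$.
2. We add convexity to the weight where this dissipation concentrates. The drift is then absorbed cell by cell, using the restriction theorem for the circle. Weights adapted to rough terms go back to Wolff [16]. Convexification combined with local parametrices was developed for scalar equations by Koch and Tataru [8].
3. We use no Carleman estimate at the boundary. We stop at distance $k^{-2/3}$ from the wall and let the viscosity damp the remaining layer. The resulting decay is fast enough for an iteration of Lebeau–Robbiano type [9, 11].

Section 2 collects basic facts. Section 3 contains the main estimate, and Section 4 deduces observability from it. The nonlinear system is treated in Section 5. Two technical lemmas are proven in the Appendix.

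**Notation.** We write $\|\cdot\|$ and $(\cdot,\cdot)$ for the norm and scalar product of $L^2$ in space, and $L^rX$ for $L^r(J;X)$ when the interval $J$ is clear. Summing over repeated indices, we set
$$(Dq)_{ij}=\partial_iq_j+\partial_jq_i,\qquad(\operatorname{curl}q)_{ij}=\partial_iq_j-\partial_jq_i,\qquad(\operatorname{div}w)_j=\partial_iw_{ij}.$$
The letters $c,C$ denote positive constants that may change from line to line.

## 2. Preliminaries

### 2.1. Functional spaces and admissible drifts

Let $H$ and $V$ be the closures, in $L^2(\Omega)^d$ and $H^1(\Omega)^d$, of the smooth compactly supported divergence-free fields. For a cylinder $Q=J\times B$ and $j\in\{0,1\}$, put
$$\|q\|_{Y^j(Q)}=\|q\|_{L^\infty(J;H^j(B))}+\|q\|_{L^2(J;H^{j+1}(B))}.$$
We omit $Q$ when the norm is taken over the whole domain of $q$.

**Definition 2.1.** A field $a\in L^2(J;V)$, extended by zero to $\mathbb R^d$, is *admissible on $J$* if for every $\varepsilon>0$ there is a nonnegative $g_\varepsilon\in L^1(J)$ such that, for almost every $t$,
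$$\big\||a(t)|\,z\big\|^2\le\varepsilon^2\|\nabla z\|^2+g_\varepsilon(t)\|z\|^2\qquad\text{for all }z\in H^1(\mathbb R^d). \tag{2.1}$$

The targets in the Main Theorem are admissible. Indeed, for $\beta>d$ we have
$$\||a|z\|\le C\|a\|_{L^\beta}\|z\|^{1-d/\beta}\|\nabla z\|^{d/\beta},$$
so we can take $g_\varepsilon=C_\varepsilon\|a\|_{L^\beta}^{2\beta/(\beta-d)}$. This covers the Serrin class. It also covers every planar weak solution, since these belong to $L^4L^4$. Finally, if $d=3$ and $a\in C(\bar J;L^3)$, we split $a$ into a bounded field and a field that is small in $L^\infty L^3$.

From now on $\varepsilon\le\varepsilon_0$, where $\varepsilon_0=\varepsilon_0(\Omega)\le\frac14$ is small enough for the next lemma.

### 2.2. The adjoint system and the smoothing property

The adjoint of the Oseen–Stokes system with drift $a$ is
$$-\partial_tq-\Delta q-(Dq)a+\nabla p=0,\qquad\operatorname{div}q=0,\qquad q|_{\partial\Omega}=0. \tag{2.2}$$
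A *strong solution* on $J$ is a solution in $\mathcal S(J)=C(\bar J;V)\cap L^2(J;H^2)\cap H^1(J;H)$.

**Lemma 2.2.** *Let $a$ be admissible on $J=(t_0,t_1)$, with $\int_Jg_\varepsilon\le G$. For every $q(t_1)\in V$, system (2.2) has a unique strong solution. It satisfies*
$$-\tfrac{d}{dt}\|q\|^2+\|\nabla q\|^2\le8g_\varepsilon\|q\|^2, \tag{2.3}$$
$$\|q\|_{\mathcal S(J)}\le Ce^{CG}\|q(t_1)\|_V,\qquad\|q\|_{\mathcal S(t_0,t_1-\delta)}\le Ce^{CG}\delta^{-1/2}\|q(t_1)\|\quad(0<\delta<|J|). \tag{2.4}$$

*Proof.* We have $|((Dq)a,q)|\le2\||a|q\|\,\|\nabla q\|\le\frac12\|\nabla q\|^2+4g_\varepsilon\|q\|^2$. This gives (2.3) and uniqueness.

Applying (2.1) to an extension of $\nabla q$, we get $\|(Dq)a\|\le C\varepsilon\|q\|_{H^2}+Cg_\varepsilon^{1/2}\|\nabla q\|$. Test the Galerkin equations with the Stokes operator applied to $q$, and use the $H^2$-regularity of the Stokes problem [15]. For small $\varepsilon$ we obtain
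$$-\tfrac d{dt}\|\nabla q\|^2+c\|q\|_{H^2}^2\le Cg_\varepsilon\|\nabla q\|^2.$$
Existence and the first bound in (2.4) follow. For the second bound, start from a time $t\in(t_1-\delta,t_1)$ at which $\|\nabla q(t)\|^2\le e^{8G}\delta^{-1}\|q(t_1)\|^2$. Such a time exists by (2.3). ∎

We shall also use the following identity, valid for all fields $q\in H^2$ and $b\in H^1$:
$$\operatorname{curl}((Dq)b)=\langle b\cdot\nabla\rangle\operatorname{curl}q+\mathcal B,\qquad\mathcal B_{ij}=\partial_ib_l(Dq)_{lj}-\partial_jb_l(Dq)_{li}. \tag{2.5}$$

## 3. The Oseen–Stokes system: an estimate on short intervals

In this section all constants depend only on $\Omega$ and $\omega$. Our goal is the following result.

**Theorem 3.1.** *There are $c_*,k_*,c,C>0$ with the following property. Let $E\ge1$, $\varepsilon=\varepsilon_*(E):=c_*E^{-8}$, and $k\ge k_*$. Let $a$ be admissible on an interval $I=(t_0,t_1)$ of length $4/k$, with*
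$$\int_I\|\nabla a\|^2dt\le\frac Ek,\qquad\int_Ig_\varepsilon\,dt\le\varepsilon^2k^{-1/2}. \tag{3.1}$$
*Then every strong solution of (2.2) on $I$ satisfies*
$$\|q(t_0)\|\le e^{-ck^{1/3}}\|q(t_1)\|+e^{Ck}\|q\|_{L^2(I\times\omega)}. \tag{3.2}$$

### 3.1. Rescaling and the weight

Let $\bar t$ be the midpoint of $I$, and put
$$s=k^2(\bar t-t),\qquad y=kx,\qquad b=k^{-1}a,\qquad g=k^{-2}g_\varepsilon.$$
We use these variables until the end of the section. Thus $|s|<2k$ and $y\in k\Omega$. With $\mathcal H=\partial_s-\Delta$ and $w=\operatorname{curl}q$, we have
$$\mathcal Hw=\operatorname{curl}((Dq)b),\qquad\Delta q=\operatorname{div}w. \tag{3.3}$$
Inequality (2.1) holds for the pair $(b,g)$, and (3.1) gives
$$\iint|\nabla b|^2\le Ek^{d-3},\qquad\int g\,ds\le\varepsilon^2k^{-1/2},\qquad\||b|Z\|_{L^2L^2}\le\varepsilon\|Z\|_{Y^0}, \tag{3.4}$$
the last bound holding for functions $Z$ on $(-2k,2k)\times\mathbb R^d$.

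Fix nonempty open sets $\omega_0\Subset\omega_1\Subset\omega_2\Subset\omega_3\Subset\omega$. By a lemma of Fursikov and Imanuvilov [4, Lemma 1.1], there is $\psi\in C^\infty(\bar\Omega)$ that is positive in $\Omega$, vanishes on $\partial\Omega$, and has no critical point in $\bar\Omega\setminus\omega_0$. We normalize it so that $\psi\le1$ and $|\nabla\psi|\le1$. Set
$$\varrho(y)=k\psi(y/k),\qquad\mathcal O=k(\Omega\setminus\bar\omega_0).$$
Extended by zero, $\varrho$ is $1$-Lipschitz on $\mathbb R^d$.

We now choose a length scale that is small where the dissipation of $b$ is large.

**Lemma 3.2.** *There is a smooth function $S\colon\mathbb R\to[\frac14,\infty)$ with $|S'|\le1$, $|S^{(j)}|\le C_jS^{1-j}$ and $\int S^{-2}\le4\pi$, such that for all $r\in[0,k]$,*
$$S(r)^2\le\min\{2k,\,1+r^2\},\qquad\iint_{\{y\in\mathcal O:\ |\varrho(y)-r|\le S(r)/4\}}|\nabla b|^2\le\frac{8Ek^{d-3}}{S(r)}. \tag{3.5}$$

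*Proof.* Define a measure on $\mathbb R$ by
$$\mu(A)=\frac{|A|}k+\frac1{Ek^{d-3}}\iint_{\{y\in\mathcal O:\ \varrho(y)\in A\}}|\nabla b|^2.$$
It has no atoms, because $\nabla\varrho\ne0$ in $\mathcal O$. Starting from $r_1=0$, define $r_{i+1}=r_i+l_i$ by the condition $l_i\,\mu([r_i,r_{i+1}])=1$. Stop as soon as $r_{i+1}\ge k$. Then $l_i\le\sqrt k$, and $\sum1/l_i\le3$ by (3.4). In particular there are finitely many steps.

Add the pair $r_0=0$, $l_0=1$, and put
$$S^{-2}=\sum_{i\ge0}F_i,\qquad F_i(r)=\frac1{l_i^2+(r-r_i)^2}.$$
We have $S^{-2}\le(\sum1/l_i)^2\le16$ and $\int S^{-2}=\pi\sum1/l_i\le4\pi$. The bounds on the derivatives follow from $|F_i'|\le2F_i^{3/2}$, $|F_i^{(j)}|\le C_jF_i^{1+j/2}$ and $F_i\le S^{-2}$. The first bound in (3.5) follows from $S^2\le1/F_i$, used for $i=0$ and for the interval containing $r$.

Finally, suppose that $[r_i,r_{i+1}]$, $i\ge1$, meets $[r-S(r)/4,\,r+S(r)/4]$. Then $S(r)\le l_i+|r-r_i|\le2l_i+S(r)/4$, so $l_i\ge3S(r)/8$. There are at most three such intervals, and each has measure $1/l_i\le8/(3S(r))$. ∎

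The function $R(y)=S(\varrho(y))$ is $1$-Lipschitz, and $\frac14\le R\le\sqrt{2k}$. Take a smooth function $\vartheta\colon\mathbb R\to[0,1]$ that vanishes on $[-\frac14,\frac14]$ and equals $1$ outside $[-\frac12,\frac12]$. For parameters $\lambda_0,\tau_0\ge1$, define
$$h(r)=\tau_0\int_0^r\exp\Big(\lambda_0\int_0^{r'}S^{-2}\Big)dr',\qquad\Phi(s,y)=h(\varrho(y))-\tau_0e^{4\pi\lambda_0}k\,\vartheta(s/k).$$
On $[0,k]$ we have $\tau_0\le h'\le\tau_0e^{4\pi\lambda_0}$. In particular $\Phi\le0$ for $|s|\ge k/2$.

For points $z=(s,y)$ and $z_0=(s_0,y_0)$, we also set
$$\Lambda_{z_0}(z)=\frac{R(y_0)R(y)}{R(y_0)^2+|z-z_0|^2}.$$
Since $R(y)\le R(y_0)+|z-z_0|$, the function $\Lambda=\Lambda_{z_0}$ satisfies
$$\Lambda\le\min\{2,\,R(y)/R(y_0)\},\qquad|\nabla_{s,y}\log\Lambda|+|\Delta\log\Lambda|\le C/R. \tag{3.6}$$

**Lemma 3.3.** *The parameters $\lambda_0,\tau_0$ can be fixed, depending only on $\Omega$ and $\omega$, so that for every $\Lambda=\Lambda_{z_0}$,*
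$$\big\|\Lambda^3R^{-1}e^\Phi(|u|+|\nabla u|)\big\|_{L^2L^2}\le C\|\Lambda^3e^\Phi\mathcal Hu\|_{L^2L^2} \tag{3.7}$$
*for all $u\in L^2H^2\cap H^1L^2$ with compact support in $(-k,k)\times\mathcal O$. Likewise, at each fixed $s$,*
$$\big\|\Lambda^3R^{-1}e^\Phi(|u|+|\nabla u|)\big\|\le C\|\Lambda^3e^\Phi\Delta u\| \tag{3.8}$$
*for all $u\in H^2$ with compact support in $\mathcal O$.*

The proof is in Section A.1. With the parameters so fixed, we have $|\nabla_{s,y}\Phi|\le C$ and $|\nabla^2_{s,y}\Phi|\le CR^{-2}$. In $\mathcal O$ we also have $|\nabla\Phi|\ge c$.

### 3.2. Cells and local spaces

We use the cutoff
$$\eta(s,y)=\eta_0(s/k)\,\eta_1(k^{-1/3}\varrho(y))\,\eta_2(y/k),$$
where the factors are smooth functions with values in $[0,1]$ such that:

- $\eta_0=1$ on $[-\frac23,\frac23]$, and $\eta_0=0$ outside $[-\frac34,\frac34]$;
- $\eta_1=0$ on $(-\infty,1]$, and $\eta_1=1$ on $[2,\infty)$;
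- $\eta_2=0$ near $\bar\omega_0$, and $\eta_2=1$ outside $\omega_1$.

The *cell* with centre $z_Q=(s_Q,y_Q)\in\operatorname{supp}\eta$ is the cylinder
$$Q=J_Q\times B_Q=\{|s-s_Q|<R_Q/4,\ |y-y_Q|<R_Q/4\},\qquad R_Q=R(y_Q).$$
On $Q$ we have $\frac34R_Q\le R\le\frac54R_Q$. By (3.5), $R_Q\le2\varrho(y_Q)$, so that $\frac12\varrho(y_Q)\le\varrho\le\frac32\varrho(y_Q)$ on $Q$. For large $k$ it follows that $\bar Q\subset(-\frac45k,\frac45k)\times\mathcal O$.

Fix a maximal family of cells such that the concentric cylinders $\frac1{50}Q$ are disjoint. Since $R$ is $1$-Lipschitz, the cylinders $\frac18Q$ cover $\operatorname{supp}\eta$. Moreover, intersecting cells have comparable sizes, each cell meets at most $C$ others, and there are at most $Ck^{d+1}$ cells.

A *bump* on $Q$ is a smooth function supported in $Q$ whose derivatives of order $j$ are bounded by $C_jR_Q^{-j}$. Choose bumps $\chi_Q$ supported in $\frac14Q$, with $\sum\chi_Q=1$ near $\operatorname{supp}\eta$. Choose also bumps $\tilde\chi_Q$ equal to $1$ on $\frac12Q$.

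Write $\Lambda_Q=\Lambda_{z_Q}$. By (3.6), this function varies by a bounded factor on each cell, and $\Lambda_Q\ge c$ on $Q$. Therefore
$$\sum_{Q'}\sup_{Q'}\Lambda_Q^5\le C\int\Lambda_Q^5R^{-d-1}dz\le C\int_{\mathbb R^{1+d}}\frac{R_Q^5\,dz}{(R_Q+|z-z_Q|)^{6+d}}\le C. \tag{3.9}$$

Next we freeze the weight on a cell $Q$. Put
$$\gamma=\nabla\Phi(z_Q),\qquad\sigma=\partial_s\Phi(z_Q),\qquad e_Q=\exp\big(\Phi(z_Q)+\sigma(s-s_Q)+\gamma\cdot(y-y_Q)\big).$$
Then $c\le|\gamma|\le C$, $|\sigma|\le C$, and $ce^\Phi\le e_Q\le Ce^\Phi$ on $Q$. When only one cell is involved, we write $R$ for $R_Q$ and often drop the subscript $Q$.

A subscript $\gamma$ on a differential operator means that $\nabla$ is replaced by $\nabla_\gamma=\nabla-\gamma$. Thus $e_Q\nabla u=\nabla_\gamma(e_Qu)$. The symbol of $\Delta_\gamma$ is
$$\ell(\xi)=|\gamma|^2-|\xi|^2-2i\gamma\cdot\xi.$$
We also set
$$n(\xi)=|\xi|^2-|\gamma|^2-\sigma,\qquad m(\xi)=|n(\xi)|+R^{-1},$$
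and we let $n(D)$, $m(D)$ be the corresponding spatial Fourier multipliers. Then
$$P:=e_Q\mathcal He_Q^{-1}=\partial_s+2\gamma\cdot\nabla+n(D).$$
We shall invert the operator
$$\tilde P=P+R^{-1}\operatorname{sgn}n(D),\qquad\operatorname{sgn}0:=1.$$

On $\mathbb R\times\mathbb R^d$ define the norms
$$\|G\|_{X}=\|G\|_{L^\infty L^2}+\|m(D)^{1/2}G\|_{L^2L^2},\qquad\|F\|_{X'}=\sup_{\|G\|_X\le1}|\langle F,G\rangle|.$$
Fix a constant $K\ge1$, the same for all cells, such that $|\ell|\ge|\xi|^2/2$ and $m\ge|\xi|^2/2$ for $|\xi|\ge K$. Write $G=G^\flat+G^\sharp$, where $G^\flat$ is the part with spatial frequencies $|\xi|\le K$. Since $m\ge c(1+|\xi|^2)/R$, we have
$$\|G\|_{L^2H^1}\le CR^{1/2}\|G\|_X,\qquad\|F\|_{X'}\le CR^{1/2}\|F\|_{L^2H^{-1}},\qquad\|G^\sharp\|_{Y^0}\le C\|G\|_X. \tag{3.10}$$

**Lemma 3.4.**

*(i) Multiplication by a bump on $Q$ is bounded on $X_Q$. If $Q'$ meets $Q$, then the norms of $X_Q$ and $X_{Q'}$ are equivalent and $\tilde\chi_Qe_Q/e_{Q'}$ is a bump on $Q$.*

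*(ii) The operator $\tilde P$ is a bijection from $L^2H^1\cap H^1H^{-1}$ onto $L^2H^{-1}$, and $\|W\|_X\le C\|\tilde PW\|_{X'}$.*

*Proof.* (i) We have $m(\xi+\xi')\le Cm(\xi)(1+R|\xi'|)^2$. On the other hand, the spatial Fourier transform of a bump $\chi$ satisfies $\int|\hat\chi(s,\xi')|(1+R|\xi'|)\,d\xi'\le C$. Minkowski's inequality gives the first claim. The other two claims hold because the values of $(\gamma,\sigma)$ for $Q$ and $Q'$ differ by at most $C/R$.

(ii) Let $\varsigma$ be the time frequency. The symbol of $\tilde P$ is $i(\varsigma+2\gamma\cdot\xi)+m\operatorname{sgn}n$. Its modulus is comparable to $|\varsigma|+1+|\xi|^2$, with constants depending on $R$. This gives bijectivity.

Split $W=W_++W_-$ according to the sign of $n$. Then
$$\tfrac12\tfrac d{ds}\|W_\pm\|^2\pm\|m(D)^{1/2}W_\pm\|^2=\langle\tilde PW,W_\pm\rangle.$$
Integrate over $(-\infty,s)$ for the plus sign and over $(s,\infty)$ for the minus sign. We obtain $\|W\|_X^2\le C\|\tilde PW\|_{X'}\|W\|_X$. ∎

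Take coordinates $y=(y_1,y')$ with the $y_1$-axis along $\gamma$. Let $L^{4,r}$ denote the space $L^4(\mathbb R^{d-1}_{y'};L^r(\mathbb R_{y_1}))$. The next lemma is proven in Section A.2.

**Lemma 3.5.** *The space $H^1(\mathbb R^d)$ is continuously embedded in $L^{4,2}$ and in $L^{4,\infty}$. Moreover,*
$$\|G\|_{L^2L^3}\le CR^{1/3}\|G\|_X,\qquad\|G\|_{L^2L^{4,2}}\le CR^{(5-d)/8}\|G\|_X, \tag{3.11}$$
*and every $Z\in L^2(\mathbb R^d)$ with $Z=Z^\flat$ satisfies*
$$\|Z\|_{L^{4,\infty}}\le CR^{(4-d)/8}\big(\|\Delta_\gamma Z\|+R^{-1}\|Z\|\big). \tag{3.12}$$

### 3.3. Proof of Theorem 3.1

Call a cell *regular* if $\eta=1$ on it, and *singular* otherwise. Put $\theta=\eta w$ and define
$$\mathcal N=\max_Q\|e_Q\chi_Q\theta\|_{X_Q},\qquad\mathcal F_Q=\|e_Q\chi_Q\mathcal H\theta\|_{X'_Q},\qquad\mathcal F=\max_Q\mathcal F_Q,$$
$$\mathcal E=\sum_{Q\text{ singular}}\big(\sup_Qe^\Phi\big)\|q\|_{Y^1(Q)},\qquad\mathcal M=\mathcal N+\mathcal E.$$
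These quantities are finite because $q$ is a strong solution. Writing $\theta=\sum\chi_{Q'}\theta$ and using Lemma 3.4(i), we get
$$\|e_Q\tilde\chi_Q\theta\|_{X_Q}\le C\mathcal N. \tag{3.13}$$
There are six steps.

**Step 1:** *the vorticity satisfies $\mathcal N\le C\mathcal F$.* For each cell put
$$W_Q=\tilde P^{-1}(e_Q\chi_Q\mathcal H\theta),\qquad\theta_Q=\tilde\chi_Qe_Q^{-1}W_Q.$$
By Lemma 3.4(ii) and (3.10), $\|W_Q\|_{L^2H^1}\le CR_Q^{1/2}\mathcal F$. The function
$$e_Q(\mathcal H\theta_Q-\chi_Q\mathcal H\theta)=[P,\tilde\chi_Q]W_Q+\tilde\chi_Q(P-\tilde P)W_Q$$
is supported in $Q$, and its norm in $L^2L^2$ is at most $CR_Q^{-1/2}\mathcal F$.

Hence $\theta'=\theta-\sum\theta_Q$ has compact support and $\mathcal H\theta'\in L^2L^2$. By parabolic regularity, (3.7) applies to it. Take $\Lambda=\Lambda_Q$. By (3.6), $R_{Q'}^{-1}\Lambda_Q\le CR_Q^{-1}$ on $Q'$. So (3.9) gives
$$R_Q^{-2}\big\|e^\Phi(|\theta'|+|\nabla\theta'|)\big\|^2_{L^2(Q)}\le C\mathcal F^2\sum_{Q'}R_{Q'}^{-1}\sup_{Q'}\Lambda_Q^6\le CR_Q^{-1}\mathcal F^2.$$
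Adding back the functions $\theta_{Q'}$ for the cells that meet $Q$, we find
$$\big\|e^\Phi(|\theta|+|\nabla\theta|)\big\|_{L^2(Q)}\le CR_Q^{1/2}\mathcal F.$$

Consequently $\tilde P(e_Q\chi_Q\theta)-e_Q\chi_Q\mathcal H\theta$ has norm at most $CR_Q^{-1/2}\mathcal F$ in $L^2L^2$. By (3.10), its norm in $X'_Q$ is at most $C\mathcal F$. Lemma 3.4(ii) now gives $\mathcal N\le C\mathcal F$.

**Step 2:** *the velocity.* We claim that, for every cell,
$$\sup_{s\in J_Q}\big\|e^\Phi\big(|\eta q|+|\nabla(\eta q)|\big)(s)\big\|_{L^2(B_Q)}\le CR_Q\mathcal M. \tag{3.14}$$
Fix $s$. By (3.3), $\Delta(\eta q)=\operatorname{div}\theta+r$, where $r$ is supported in the singular cells and $\|e^\Phi r\|\le C\mathcal E$. Put
$$V_Q=(\Delta-1)^{-1}(e_Q\chi_Q\operatorname{div}\theta),\qquad q_Q=\tilde\chi_Qe_Q^{-1}V_Q.$$
By (3.13), $\|V_Q\|_{H^1}\le C\mathcal N$. In the expression
$$e_Q(\Delta q_Q-\chi_Q\operatorname{div}\theta)=\Delta_\gamma(\tilde\chi_QV_Q)-\tilde\chi_Q(\Delta-1)V_Q$$
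the second derivatives of $V_Q$ cancel. So its $L^2$-norm is at most $C\mathcal N$. Apply (3.8), with $\Lambda=\Lambda_Q$, to $\eta q-\sum q_{Q'}$, and use (3.9). Adding back the neighbouring $q_{Q'}$ gives (3.14).

**Step 3:** *the drift on a regular cell.* We claim that
$$\mathcal F_Q\le C\big(\varepsilon+\min\{\varepsilon R^2,\ E^{1/2}R^{-1/8}\}\big)\mathcal M\qquad\text{if }Q\text{ is regular}. \tag{3.15}$$

*(a) Decomposition of the solution.* Put $U=e_Q\tilde\chi q$ and $W=e_Q\tilde\chi w$. By (3.3), (3.13) and (3.14),
$$\|W\|_X\le C\mathcal M,\qquad\|U\|_{L^\infty H^1}\le CR\mathcal M,$$
$$\Delta_\gamma U=\operatorname{div}_\gamma W+f_1,\qquad\operatorname{curl}_\gamma U=W+f_2,\qquad\|f_1\|_{L^\infty L^2}+\|f_2\|_{L^\infty L^2}\le C\mathcal M.$$
Here we used that each term of $f_1$ and $f_2$ contains a derivative of $\tilde\chi$.

Write $U=U_1+U_2$, where
$$U_1=\Delta_\gamma^{-1}\operatorname{div}_\gamma W^\sharp,\qquad U_2=U^\flat+\Delta_\gamma^{-1}f_1^\sharp.$$
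We have $\|\Delta_\gamma^{-1}f_1^\sharp\|_{L^\infty H^2}\le C\mathcal M$. Also, $\Delta_\gamma U^\flat$ and $\operatorname{curl}_\gamma U^\flat$ are bounded by $C\mathcal M$ in $L^\infty L^2$. Hence (3.10) and Lemma 3.5 give
$$\|U_1\|_{Y^1}+\|\nabla_\gamma\operatorname{curl}_\gamma U_2\|_{L^\infty L^2}\le C\mathcal M,\qquad\|\nabla_\gamma U_2\|_{L^\infty L^{4,\infty}}\le CR^{(4-d)/8}\mathcal M. \tag{3.16}$$
Furthermore $\|U_2\|_{L^\infty H^2}\le CR\mathcal M$ and $|J_Q|\le R$, so that $\|U\|_{Y^1}\le CR^{3/2}\mathcal M$.

*(b) Decomposition of the drift.* Let $\bar b(s)$ be the mean of $b(s)$ over $B_Q$. Take in (2.1) a cutoff at scale $R$ that equals $1$ on $B_Q$. This gives $|\bar b|^2\le C(\varepsilon^2R^{-2}+g)$. By (3.4) and $R\le\sqrt{2k}$,
$$\|\bar b\|_{L^2(J_Q)}\le C\varepsilon R^{-1/2}. \tag{3.17}$$
Put $\tilde b=\tilde\chi(b-\bar b)$. The Poincaré–Sobolev inequality and (3.5) give
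$$\delta:=\|\tilde b\|_{L^2L^6}+\|\nabla\tilde b\|_{L^2L^2}\le CR^{(3-d)/3}\Big(\frac{Ek^{d-3}}R\Big)^{1/2}.$$
Since $R^2\le2k$, this means that
$$\delta\le CE^{1/2}R^{-1/2}\quad(d=3),\qquad\delta\le CE^{1/2}R^{-7/6}\quad(d=2). \tag{3.18}$$

*(c) The estimate.* Let $\|G_0\|_X\le1$ and put $G=\chi G_0$, so that $\|G\|_X\le C$. By (3.3) and (2.5),
$$\langle e_Q\chi\mathcal H\theta,G_0\rangle=\big\langle\langle\bar b\cdot\nabla_\gamma\rangle W,G\big\rangle+\mathcal T(U,G),\qquad\mathcal T(U,G):=\big\langle\operatorname{curl}_\gamma((D_\gamma U)\tilde b),G\big\rangle.$$
After an integration by parts, the first term is bounded by
$$C\|\bar b\|_{L^2(J_Q)}\|W\|_{L^\infty L^2}\|G\|_{L^2H^1}\le C\varepsilon\mathcal M,$$
by (3.10) and (3.17).

For the bilinear form $\mathcal T$ we have two bounds, valid for arbitrary arguments $U'$ and $G'$. Moving the curl onto $G'$ and using (3.4) and (3.17), we get
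$$|\mathcal T(U',G')|\le C\varepsilon\|U'\|_{Y^1}\|G'\|_{L^2H^1}. \tag{3.19}$$
Using (2.5) instead, we get
$$|\mathcal T(U',G')|\le C\iint\big(|\tilde b|\,|\nabla_\gamma\operatorname{curl}_\gamma U'|+|\nabla\tilde b|\,|\nabla_\gamma U'|\big)|G'|. \tag{3.20}$$

From (3.19) and (3.10) we obtain at once $|\mathcal T(U,G)|\le C\varepsilon R^2\mathcal M$. For the other bound in (3.15), split $\mathcal T(U,G)$ into three terms.

- By (3.19), (3.16) and (3.10), $|\mathcal T(U_1,G^\sharp)|\le C\varepsilon\mathcal M$.
- The function $G^\flat$ is bounded in $L^\infty(L^3\cap L^\infty)$, by Bernstein's inequality. So (3.20) and (3.16) give $|\mathcal T(U_1,G^\flat)|\le C\delta\mathcal M$.
- By (3.20), Hölder's inequality, (3.16) and (3.11),
$$|\mathcal T(U_2,G)|\le C\delta\big(\mathcal M\|G\|_{L^2L^3}+\|\nabla_\gamma U_2\|_{L^\infty L^{4,\infty}}\|G\|_{L^2L^{4,2}}\big)\le C\delta\big(R^{1/3}+R^{(9-2d)/8}\big)\mathcal M.$$

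The largest power of $R$ here is $R^{3/8}$ for $d=3$ and $R^{5/8}$ for $d=2$. In view of (3.18), this proves (3.15).

**Step 4:** *absorption.* The minimum in (3.15) is at most
$$(\varepsilon R^2)^{1/17}(E^{1/2}R^{-1/8})^{16/17}=(\varepsilon E^8)^{1/17}=c_*^{1/17}.$$
On a singular cell we use $\mathcal H\theta=\eta\operatorname{curl}((Dq)b)+[\mathcal H,\eta]w$. Together with (3.10), and with (3.4) applied to $\tilde\chi_Q\nabla q$, this gives $\mathcal F_Q\le CR_Q^{1/2}\mathcal E$.

Choose $c_*$ small. Then Step 1 yields $\mathcal N\le\frac12\mathcal M+Ck^{1/4}\mathcal E$, and so $\mathcal M\le Ck^{1/4}\mathcal E$. Summing (3.14) over the cells, we obtain
$$\sup_s\|e^\Phi\eta q(s)\|\le k^C\mathcal E. \tag{3.21}$$

For large $k$, every singular cell is contained in one of the sets
$$\{|s|\ge k/2\},\qquad\{\varrho\le6k^{1/3}\},\qquad(-\tfrac45k,\tfrac45k)\times k\omega_2.$$
On the first two sets $\Phi\le h(6k^{1/3})$, and on the third $\Phi\le Ck$. On the other hand, consider the points with $|s|\le k/4$, $\varrho\ge7k^{1/3}$ and $y\notin k\omega_1$. There $\eta=1$ and $\Phi\ge h(6k^{1/3})+k^{1/3}$.

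Put $N_0=\|q(-2k)\|$. By the smoothing estimate (2.4), the norm of $q$ in $Y^1$ and that of $\partial_sq$ in $L^2L^2$, both over $|s|<k$, are at most $k^CN_0$. Therefore (3.21) implies
$$\Theta:=\sup_{|s|\le k/4}\|q(s)\|_{L^2(\{\varrho\ge7k^{1/3}\})}\le k^Ce^{-k^{1/3}}N_0+e^{Ck}\|\kappa q\|_{Y^1}. \tag{3.22}$$
Here $\kappa$ is a cutoff supported in $(-k,k)\times k\omega_3$, equal to $1$ on $[-\frac45k,\frac45k]\times k\omega_2$, with derivatives bounded uniformly in $k$. The last term in (3.22) also accounts for the points $y\in k\omega_1$.

**Step 5:** *the observation.* Let $A=\|q\|_{Y^0((-k,k)\times k\omega_3)}$. Testing the first equation in (3.3) with $\kappa^2w$ gives
$$\|\kappa w\|_{Y^0}\le C\|\kappa(Dq)b\|_{L^2L^2}+CA.$$
Since $\kappa|\nabla q|\le|\nabla(\kappa q)|+|\nabla\kappa||q|$, inequality (3.4) gives
$$\|\kappa(Dq)b\|_{L^2L^2}\le C\varepsilon\|\kappa q\|_{Y^1}+CA.$$
The div–curl identity for the compactly supported field $\kappa q$ gives $\|\kappa q\|_{Y^1}\le C\|\kappa w\|_{Y^0}+CA$. For $c_*$ small, these three bounds imply $\|\kappa q\|_{Y^1}\le CA$.

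Put $N_1=\|q\|_{L^2((-k,k)\times k\omega)}$. Let $\kappa'(y)$ be a cutoff supported in $k\omega$ and equal to $1$ on $k\omega_3$. Over $|s|<k$ we have
$$\|\nabla(\kappa'q)\|^2_{L^2L^2}\le N_1\|\Delta(\kappa'q)\|_{L^2L^2},\qquad\|\kappa'q\|^2_{L^\infty L^2}\le k^{-1}N_1^2+2N_1\|\partial_sq\|_{L^2L^2}.$$
Thus $A^2\le k^CN_0N_1$. By (3.22) and Young's inequality,
$$\Theta\le k^Ce^{-k^{1/3}}N_0+e^{Ck}N_1. \tag{3.23}$$

**Step 6:** *the boundary layer.* Since $\psi\ge c\operatorname{dist}(\cdot,\partial\Omega)$, Hardy's inequality gives
$$\|q(s)\|^2_{L^2(\{\varrho<7k^{1/3}\})}\le Ck^{2/3}\|\nabla q(s)\|^2.$$
So, for $|s|\le k/4$, the energy inequality (2.3) becomes
$$\tfrac d{ds}\|q\|^2+ck^{-2/3}\|q\|^2\le8g\|q\|^2+ck^{-2/3}\Theta^2.$$
Integrate this from $-k/4$ to $k/4$, and use (2.3) on the rest of $(-2k,2k)$. We obtain
$$\|q(2k)\|\le Ce^{-ck^{1/3}}N_0+C\Theta.$$
Now insert (3.23) and return to the original variables. For $k\ge k_*$ the powers of $k$ are absorbed in the exponentials, and (3.2) follows. ∎

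## 4. The Oseen–Stokes system: null controllability

**Theorem 4.1.** *Let $E\ge1$, $G>0$ and $\varepsilon=\varepsilon_*(64E)$. Let $a$ be admissible on an interval $J=(t_0,t_0+T)$, $T\le1$, with*
$$\int_J\|\nabla a\|^2dt\le ET,\qquad\int_Jg_\varepsilon\,dt\le G. \tag{4.1}$$
*Then every strong solution of (2.2) on $J$ satisfies*
$$\|q(t_0)\|\le e^{C/T^3}\|q\|_{L^2(J\times\omega)},\qquad C=C(\Omega,\omega,E,G).$$

Every admissible drift satisfies (4.1) for some $E$ and $G$. In particular, a strong solution that vanishes in $J\times\omega$ vanishes identically. We do not claim that the exponent $3$ is optimal.

The proof uses the following selection of a time.

**Lemma 4.2.** *Under the first condition in (4.1), there is $t_*\in[t_0+T/2,\,t_0+T]$ such that*
$$\int_t^{t_*}\|\nabla a\|^2\le2E(t_*-t)\qquad\text{for all }t\in[t_0,t_*].$$

*Proof.* Let $t_*$ minimize $F(t)=\int_{t_0}^t\|\nabla a\|^2-2E(t-t_0)$ on $\bar J$. The stated inequality is $F(t_*)\le F(t)$. Moreover, $-2E(t_*-t_0)\le F(t_*)\le F(t_0+T)\le-ET$. ∎

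*Proof of Theorem 4.1.* Put $r=t_*-t_0$ and $t_j=t_*-2^{-j}r$. Let $L\ge1$ be a large constant depending on $\Omega,\omega,E,G$, and let $n_0=\lceil L/r^2\rceil$. Divide $(t_j,t_{j+1})$ into $n_j=4^jn_0$ intervals of equal length. This length is $4/k_j$, where $k_j=8^{j+1}n_0/r$. We have
$$k_{j+1}=8k_j,\qquad k_0\le16L/r^3,\qquad k_j\ge8L,\qquad\tfrac14L^{1/3}k_j^{2/3}\le n_j\le k_j.$$

By Lemma 4.2, the mean of $\|\nabla a\|^2$ over $(t_j,t_{j+1})$ is at most $4E$. Hence at most a quarter of the intervals $I$ have $\int_I\|\nabla a\|^2>64E/k_j$. Likewise, at most a quarter have $\int_Ig_\varepsilon>4G/n_j$. For large $L$ we have $4G/n_j\le\varepsilon^2k_j^{-1/2}$ and $k_j\ge k_*$. So Theorem 3.1, with $64E$ in place of $E$, applies on at least half of the intervals.

Use (3.2) on those intervals and (2.3) on the others. With $O=\|q\|_{L^2(J\times\omega)}$, this gives
$$\|q(t_j)\|\le e^{4G}\Big(e^{-cn_jk_j^{1/3}/2}\|q(t_{j+1})\|+n_je^{Ck_j}O\Big),$$
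where $c$ and $C$ are the constants of Theorem 3.1. Set $C_1=C+2$. Since $n_jk_j^{1/3}\ge\frac14L^{1/3}k_j$, for large $L$ we have
$$\|q(t_j)\|\le e^{-14C_1k_j}\|q(t_{j+1})\|+e^{C_1k_j}O.$$
Multiplying by $e^{-2C_1k_j}$, we get
$$e^{-2C_1k_j}\|q(t_j)\|-e^{-2C_1k_{j+1}}\|q(t_{j+1})\|\le e^{-C_1k_j}O.$$
Sum over $j\ge0$. Since $q$ is bounded in $H$ and $r\ge T/2$, the theorem follows. ∎

**Corollary 4.3.** *Under the assumptions of Theorem 4.1, there is a linear operator $\mathcal C_J\colon H\to L^2(J\times\omega)$, of norm at most $e^{C/T^3}$, such that*
$$(v_0,q(t_0))+\int_J(\mathcal C_Jv_0,q)_{L^2(\omega)}\,dt=0 \tag{4.2}$$
*for all $v_0\in H$ and all strong solutions $q$ of (2.2) on $J$.*

*Proof.* By Theorem 4.1, the functional $q|_{J\times\omega}\mapsto-(v_0,q(t_0))$ is well defined and bounded. Take its Riesz representative in the closure of the space of these restrictions. ∎

Identity (4.2) says that the control $\mathcal C_Jv_0$ drives the Oseen–Stokes system from $v_0$ to zero.

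## 5. Controllability of the Navier–Stokes system

### 5.1. Solutions of the nonlinear system

With $a=\hat u$, the field $u=\hat u+v$ solves (1.1) if and only if
$$\partial_tv-\Delta v+\langle a\cdot\nabla\rangle v+\langle v\cdot\nabla\rangle a+\langle v\cdot\nabla\rangle v+\nabla p=\zeta,\qquad\operatorname{div}v=0,\qquad v|_{\partial\Omega}=0. \tag{5.1}$$
A *weak solution* of (1.1) or (5.1) on $J$ is a weakly continuous function $\bar J\to H$ that belongs to $L^2(J;V)$ and satisfies the equation in $V'$, in the sense of distributions in time.

Let $a$ be admissible on $J=(t_0,t_1)$, with $|J|\le1$ and $\int_Jg_\varepsilon\le G$. The Galerkin approximations of (5.1) satisfy
$$\tfrac d{dt}\|v\|^2+\|\nabla v\|^2\le(8g_\varepsilon+1)\|v\|^2+\|\zeta\|^2.$$
The usual compactness argument [15, Chapter III] then gives, for every $v(t_0)\in H$, a weak solution such that
$$\|v(t)\|^2+\int_{t'}^t\|\nabla v\|^2\le e^{8G+1}\Big(\|v(t')\|^2+\int_{t'}^t\|\zeta\|^2\Big)\qquad(t'\le t\le t_1), \tag{5.2}$$
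for $t'=t_0$ and for almost every $t'\in J$. We call such a solution an *energy solution*. For $d=2$ and $a=\hat u$ it is the unique weak solution.

A weak solution has $\partial_tv\in L^{4/3}V'$. It can therefore be tested with a strong solution $q$ of (2.2), by approximating $q$ with its projections on Stokes eigenfunctions. This gives
$$(v(t),q(t))=(v(t_0),q(t_0))+\int_{t_0}^t\Big((\zeta,q)+\int_\Omega v_iv_j\partial_iq_j\,dx\Big)dt'. \tag{5.3}$$

For an orthogonal projection $\Pi$ in $L^2(\omega)^d$, put
$$\rho(\Pi)=\sup\{\|(1-\Pi)z\|_{L^2(\omega)}:\ \|z\|_V\le1\}.$$

**Lemma 5.1.** *Let $J=(t_0,t_0+2T)$ with $2T\le1$, and let $a$ be admissible on $J$ and satisfy (4.1), with $\varepsilon=\varepsilon_*(64E)$. Let $J'$ be the first half of $J$. Take $\zeta=\Pi\mathcal C_{J'}v_0$ on $J'$, and $\zeta=0$ on $J\setminus J'$. Then every energy solution of (5.1) with $v(t_0)=v_0$ satisfies*
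$$\|v\|_{Y^0}+\|\zeta\|_{L^2}\le e^{C/T^3}\|v_0\|,\qquad\|v(t_0+2T)\|\le e^{C/T^3}\big(\rho(\Pi)+\|v_0\|\big)^{1/2}\|v_0\|,$$
*where $C=C(\Omega,\omega,E,G)$.*

*Proof.* The first bound follows from Corollary 4.3 and (5.2).

Let $t\in J\setminus J'$, and let $q$ be the strong solution of (2.2) with $q(t)=z\in V$. By (5.3), (4.2) and (2.4),
$$|(v(t),z)|\le C\big(\rho(\Pi)\|\mathcal C_{J'}v_0\|_{L^2}+\|v\|^2_{L^2L^4}\big)\|z\|_V.$$
Hence $\|v(t)\|_{V'}\le e^{C/T^3}(\rho(\Pi)+\|v_0\|)\|v_0\|$. Since $\|v\|^2\le\|v\|_{V'}\|v\|_V$, we deduce that
$$\int_{J\setminus J'}\|v\|^2dt\le e^{C/T^3}\big(\rho(\Pi)+\|v_0\|\big)\|v_0\|^2.$$
Choose $t'\in J\setminus J'$ at which (5.2) holds and $\|v(t')\|^2$ is at most twice its mean over $J\setminus J'$. Then (5.2) gives the second bound. ∎

### 5.2. Main Theorem

Part (a) of the Main Theorem is the case $a=\hat u$, $v_0=u_0-\hat u(0)$ of the next result.

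**Theorem 5.2.** *Let $a$ be admissible on $(0,T)$. There are $\delta,C>0$ such that, for every $v_0\in H$ with $\|v_0\|\le\delta$, there are $\zeta\in L^2((0,T)\times\omega)$ and a weak solution of (5.1) with*
$$v(0)=v_0,\qquad v(T)=0,\qquad\|v\|_{Y^0}+\|\zeta\|_{L^2}\le C\|v_0\|.$$

*Proof.* We may assume $T\le1$, since $v$ and $\zeta$ can be continued by zero. Choose $E\ge1$ with $\int_0^T\|\nabla a\|^2\le ET$, and let $t_*$ be given by Lemma 4.2. Put
$$t_n=t_*\big(1-(\tfrac{19}{20})^n\big),\qquad T_n=\tfrac12(t_{n+1}-t_n)=\tfrac1{40}(t_*-t_n).$$
Then $\int_{t_n}^{t_{n+1}}\|\nabla a\|^2\le80ET_n$. So Lemma 5.1 applies on every interval $(t_n,t_{n+1})$, with the same parameters $80E$ and $G=\int_0^Tg_\varepsilon$, where $\varepsilon=\varepsilon_*(64\cdot80E)$.

Apply it successively with $\Pi=1$, and put $x_n=\|v(t_n)\|$. Since $(20/19)^3<5/4$, there is $C_0\ge1$ such that
$$x_{n+1}\le e^{C_0(5/4)^n}x_n^{3/2},\qquad\|v\|_{Y^0((t_n,t_{n+1})\times\Omega)}+\|\zeta\|_{L^2((t_n,t_{n+1})\times\omega)}\le e^{C_0(5/4)^n}x_n.$$
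Take $\delta=e^{-4C_0}$. We claim that
$$x_n\le x_0\exp\big(4C_0-4C_0(5/4)^n\big).$$
Indeed, this bound for $n$ gives $x_n^{1/2}\le e^{-2C_0(5/4)^n}$. Hence $x_{n+1}\le e^{-C_0(5/4)^n}x_n$, which yields the bound for $n+1$.

It follows that $\sum_ne^{C_0(5/4)^n}x_n\le Cx_0$. Thus the concatenated functions $v$ and $\zeta$ satisfy the stated estimate on $(0,t_*)$, and $\|v(t)\|\to0$ as $t\uparrow t_*$. Extend both by zero to $(0,T)$. ∎

For $d=2$ and $a=\hat u$, the constants $\delta$ and $C$ depend only on $\Omega$, $\omega$, $T$ and a bound for $\|\hat u\|_{Y^0}$, because $g_\varepsilon=C_\varepsilon\|\hat u\|_{L^4}^4$.

### 5.3. Finite-dimensional feedback

For part (b) we truncate the control and concatenate over unit intervals, as was done for bounded trajectories in [1] and [13, Section 3]. Fix any orthonormal basis of $L^2(\omega)^d$. Let $\Pi_M$ be the orthogonal projection onto the span of its first $M$ elements.

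**Theorem 5.3.** *Let $a$ be admissible on each interval $(n,n+1)$, $n\ge0$, and suppose that*
$$\sup_n\int_n^{n+1}\big(\|\nabla a\|^2+g_\varepsilon\big)dt<\infty\qquad\text{for every }\varepsilon>0.$$
*For every $\lambda>0$ there are $M\in\mathbb N$, $\delta,C>0$, and uniformly bounded linear operators $\mathcal K_n\colon H\to L^2(n,n+1;\operatorname{range}\Pi_M)$ with the following property. If $\|v(0)\|\le\delta$, and on each interval $(n,n+1)$ the field $v$ is an energy solution of (5.1) with $\zeta=\mathcal K_nv(n)$, then*
$$\|v(t)\|\le Ce^{-\lambda t}\|v(0)\|\qquad\text{for all }t\ge0.$$

*Proof.* Lemma 5.1 applies on all the intervals $(n,n+1)$, with $T=\frac12$ and one constant $C_0=e^{8C}$. Choose $\delta$ with $C_0(2\delta)^{1/2}\le e^{-\lambda}$. The restriction map $V\to L^2(\omega)^d$ is compact, so $\rho(\Pi_M)\le\delta$ for large $M$.

Let $\mathcal K_n$ be $\Pi_M\mathcal C_{(n,n+1/2)}$, extended by zero in time. By Lemma 5.1 and induction, $\|v(n+1)\|\le e^{-\lambda}\|v(n)\|$. The first bound in that lemma covers the intermediate times. ∎

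The hypothesis holds if the norms of $\hat u$ in $L^2V$ and in the Serrin class are bounded uniformly on unit intervals. In the endpoint case it holds if the trajectory is uniformly bounded in $L^2V$ on unit intervals and is relatively compact in $L^3$. For $d=2$, the energy estimate shows that it holds for every weak solution as soon as $\sup_n\|f\|_{L^2(n,n+1;V')}<\infty$.

**Remark 5.4** (boundary controls). Let $\Gamma_{\rm c}$ be a nonempty open part of $\partial\Omega$. Enlarge $\Omega$ through $\Gamma_{\rm c}$ to a smooth domain, and place $\omega$ in the added part. The extension of $\hat u$ by zero is admissible in the larger domain, and Theorem 5.2 does not require the drift to solve any equation. Apply that theorem to the extension by zero of $u_0-\hat u(0)$, and restrict to $\Omega$. This gives a solution that reaches $\hat u(T)$ with no interior control, and whose trace vanishes outside $\Gamma_{\rm c}$.

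## Appendix

### A.1. Proof of Lemma 3.3

By density we may take $u$ smooth and real. Here $c$ and $C$ do not depend on $\lambda_0$ or $\tau_0$, while $C'$ may depend on $\lambda_0$. We write $h'$ for $h'(\varrho)$.

Recall that $h''=\lambda_0R^{-2}h'$, that $k^{-1}\le2R^{-2}$, that $|\nabla^j\varrho|\le Ck^{1-j}$, and that $c\le|\nabla\varrho|\le1$ in $\mathcal O$. With $\beta=R^{-2}h'$, these facts and Lemma 3.2 give
$$\nabla^2\Phi\ge\lambda_0\beta\,\nabla\varrho\otimes\nabla\varrho-C\beta\,\mathrm{Id},\qquad|\partial_s\Phi|\le C'h',\qquad|\partial_s^2\Phi|+|\Delta^2\Phi|+|\Delta\beta|\le C'\beta.$$

Put $v=e^\Phi u$ and $\varkappa=|\nabla\Phi|^2+\partial_s\Phi$. Then $e^\Phi\mathcal Hu=\mathcal Lv+\mathcal Av$, where
$$\mathcal Lv=-\Delta v-\varkappa v,\qquad\mathcal Av=\partial_sv+2\nabla\Phi\cdot\nabla v+(\Delta\Phi)v.$$
Since $\nabla\partial_s\Phi=0$, integration by parts gives
$$2\iint\mathcal Lv\,\mathcal Av=\iint4\nabla^2\Phi(\nabla v,\nabla v)+\big(4\nabla^2\Phi(\nabla\Phi,\nabla\Phi)+\partial_s^2\Phi-\Delta^2\Phi\big)v^2.$$
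Therefore
$$\|e^\Phi\mathcal Hu\|^2_{L^2L^2}\ge\|\mathcal Lv\|_{L^2L^2}^2+\iint\beta\big((c\lambda_0-C)h'^2-C'\big)v^2-C\iint\beta|\nabla v|^2.$$
Next, for any $\delta\in(0,1)$,
$$\iint\beta|\nabla v|^2=\iint\beta v\,\mathcal Lv+\big(\beta\varkappa+\tfrac12\Delta\beta\big)v^2\le\delta\|\mathcal Lv\|_{L^2L^2}^2+\iint\beta\big(h'^2+C'\delta^{-1}h'\big)v^2.$$

Choose first $\delta$ small, then $\lambda_0$ large, and then $\tau_0$ large. Since $h'\ge\tau_0$, the last two inequalities give
$$\iint\beta\big(h'^2v^2+|\nabla v|^2\big)\le C\|e^\Phi\mathcal Hu\|^2_{L^2L^2}.$$
As $e^\Phi|\nabla u|\le|\nabla v|+h'|v|$, it follows that
$$\tau_0^{1/2}\big\|R^{-1}e^\Phi(|u|+|\nabla u|)\big\|_{L^2L^2}\le C\|e^\Phi\mathcal Hu\|_{L^2L^2}.$$

Apply this inequality to $\Lambda^3u$. By (3.6),
$$|[\mathcal H,\Lambda^3]u|\le CR^{-1}\Lambda^3(|u|+|\nabla u|),$$
and this term is absorbed if $\tau_0$ is large enough. This proves (3.7). Omitting all the $s$-derivatives and the integration in $s$, the same computation proves (3.8). ∎

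### A.2. Proof of Lemma 3.5

The embedding into $L^{4,2}$ follows from Minkowski's inequality and $H^1(\mathbb R^{d-1})\subset L^4$. The embedding into $L^{4,\infty}$ follows from
$$\sup_{y_1}|F|^4\le4\int|F|^3|\partial_1F|\,dy_1$$
and $H^1(\mathbb R^d)\subset L^6$. By (3.10), these embeddings and $H^1\subset L^3$ prove (3.11) for $G^\sharp$.

Below, $\delta$ runs over the numbers $2^j/R$, $j\ge0$, with $\delta\le C$. We denote by $\tilde F$ the Fourier transform of $F$ in $y_1$.

*Proof of (3.11) for $G^\flat$.* Let $F$ have its spectrum in $\{|\xi|\le K,\ \delta\le m<2\delta\}$. This set has measure at most $C\delta$. Its sections at fixed $\xi_1$ have measure at most $C\delta^{(d-1)/2}$. The inequalities of Bernstein and Minkowski, with Plancherel's theorem in $y_1$, give
$$\|F\|_{L^3}\le C\delta^{1/6}\|F\|,\qquad\|F\|_{L^{4,2}}\le C\|\tilde F\|_{L^2_{\xi_1}L^4_{y'}}\le C\delta^{(d-1)/8}\|F\|.$$
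Since $\|F\|\le\delta^{-1/2}\|m(D)^{1/2}F\|$, summing over $\delta$ and integrating in time gives (3.11).

*Proof of (3.12).* Let $F$ have its spectrum in $\{|\xi|\le K,\ \delta\le|\ell|+R^{-1}<2\delta\}$. On this set $|\xi_1|\le C\delta$ and $\big||\xi'|-|\gamma|\big|\le C\delta$. We claim that
$$\|\tilde F(\xi_1,\cdot)\|_{L^4}\le C\delta^{d/8}\|\tilde F(\xi_1,\cdot)\|_{L^2}.$$
For $d=2$, and also when $\delta$ is bounded below, this is Bernstein's inequality.

For $d=3$ and small $\delta$ we use the Stein–Tomas theorem for the circle [14, Chapter IX]:
$$\Big\|\int_{\mathbb S^1}e^{iy'\cdot\xi'}\phi(\xi')\,d\xi'\Big\|_{L^6(\mathbb R^2)}\le C\|\phi\|_{L^2(\mathbb S^1)}.$$
Integrating over the radii and using the Cauchy–Schwarz inequality, we get $\|\tilde F(\xi_1,\cdot)\|_{L^6}\le C\delta^{1/2}\|\tilde F(\xi_1,\cdot)\|_{L^2}$. Interpolation with $L^2$ proves the claim.

Consequently,
$$\|F\|_{L^{4,\infty}}\le C\int_{|\xi_1|\le C\delta}\|\tilde F(\xi_1,\cdot)\|_{L^4}\,d\xi_1\le C\delta^{\frac12+\frac d8}\|F\|\le C\delta^{\frac{d-4}8}\big(\|\Delta_\gamma F\|+R^{-1}\|F\|\big).$$
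Summing over $\delta$ gives (3.12). ∎
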